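# Existence, uniqueness and mass gap for affine Toda field theories on the plane

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct the affine Toda field theories with real coupling on $\mathbb R^2$, without a mass term, in every rank and for all couplings up to and including the critical one. The Gibbs measure is unique, satisfies the Osterwalder–Schrader axioms and has a mass gap. Finite-volume measures converge to it exponentially fast in local total variation, uniformly over all boundary conditions. The proof uses no correlation inequalities of ferromagnetic type.

## 1. Introduction

Fix nonzero vectors $\alpha_1,\dots,\alpha_n\in\mathbb R^r$ and numbers $\mu_i>0$. We study the formal measure on fields $\phi:\mathbb R^2\to\mathbb R^r$
$$\exp\Big(-\int_{\mathbb R^2}\Big[\tfrac12|\nabla\phi|^2+\sum_i\mu_i\,{:}e^{\alpha_i\cdot\phi}{:}\Big]dx\Big)\,d\phi .$$
Put $\gamma_i=|\alpha_i|/\sqrt{2\pi}$. Our only assumption is
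$$\gamma_i\le2\ \text{ for all } i,\qquad \max_i\alpha_i\cdot y>0\ \text{ for all } y\neq0. \tag{A}$$

The second condition holds for the sinh-Gordon model, with vectors $\alpha,-\alpha$, and for the Bullough–Dodd model, with vectors $\alpha,-\alpha/2$. It holds for every affine Toda theory [BCDS], because the simple roots of an affine root system span $\mathbb R^r$ and satisfy a linear relation with positive coefficients. The value $\gamma=2$ is the critical value for Gaussian multiplicative chaos, and the self-dual point of the sinh-Gordon model.

### Previous results

Exponential interactions with an added mass term are well understood [AH, BD], and the conformal (non-affine) Toda theories were constructed in [CRV]. For the measure above, earlier work concerns the sinh-Gordon model.

- Guillarmou, Gunaratnam and Vargas [GGV] constructed it, with a spectral gap, on a cylinder of fixed radius for $\gamma<2$.
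- Barashkov, Oikarinen and Wong [BOW] bounded its free energy on large tori from above and below for $\gamma<2$. They noted that their bounds extend to the Bullough–Dodd model. They listed convergence of the free energy, the mass gap and the case $\gamma=2$ as open problems.
- Abdelghani, Bauerschmidt, Hofstetter and Zeitouni [ABHZ] proved a mass gap for the hierarchical model for $\gamma<2$.
- The best result on $\mathbb R^2$ is due to Abdelghani, Bauerschmidt, Bodineau and Dagallier [ABBD]. For $\gamma<\sqrt2$ they prove a uniform log-Sobolev inequality. They deduce that the limit with zero boundary conditions exists, satisfies the Osterwalder–Schrader axioms and has a mass gap. The range $\gamma\ge\sqrt2$ and uniqueness are left open. Their proof relies on correlation inequalities for a scalar field with an even potential.

### Results

Let $\phi_\delta$ be the convolution of $\phi$ with a fixed smooth radial mollifier at scale $\delta$. Put $b_i(\delta)=1$ if $\gamma_i<2$, and $b_i(\delta)=\sqrt{\log(1/\delta)}$ if $\gamma_i=2$. Define
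$$M_i[\phi]=\lim_{\delta\to0}\delta^{\gamma_i^2/2}b_i(\delta)e^{\alpha_i\cdot\phi_\delta(x)}dx,\qquad V_A(\phi)=\sum_i\mu_iM_i[\phi](A). \tag{1}$$

For an open square $Q$, let $X_Q$ be the free field with $r$ independent components, each with the Dirichlet covariance $(-\Delta_Q)^{-1}$. Let $h:Q\to\mathbb R^r$ be harmonic, with arbitrary behaviour at $\partial Q$. Whenever the denominator is positive, set
$$\nu_Q^h(F)=\frac{\mathbb E[F(X_Q+h)\,e^{-V_Q(X_Q+h)}]}{\mathbb E[e^{-V_Q(X_Q+h)}]}.$$

A law is *Gibbs in $Q$* if its restriction to $Q$ is a mixture of the measures $\nu_Q^h$. By the Markov property, this covers the model on any larger domain, torus or cylinder containing $\overline Q$.

Let $\Lambda_L=(-L,L)^2$. Write $\|\nu-\nu'\|_K$ for the supremum of $|\nu(F)-\nu'(F)|$ over functions $|F|\le1$ of the field in $\Lambda_K$.

**Theorem 1.** Assume (A). There are constants $m,C>0$ and a probability measure $\nu$ on $\mathcal S'(\mathbb R^2;\mathbb R^r)$ with the following properties.

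1. For all integers $1\le K<L$ and every law $\nu'$ that is Gibbs in $\Lambda_L$,
$$\|\nu'-\nu\|_K\le CLe^{-m(L-K)}.$$
2. The measure $\nu$ satisfies the Dobrushin–Lanford–Ruelle (DLR) equations in every square. It is the only law on distributions, tempered or not, that is Gibbs in every $\Lambda_L$.
3. The measure $\nu$ is Euclidean invariant, reflection positive and not Gaussian. Its moments satisfy the Osterwalder–Schrader axioms.
4. The reconstructed Hamiltonian $H$ is nonzero, has a unique vacuum, and has spectrum in $\{0\}\cup[m,\infty)$.

Let $X_R$ be the mean-zero free field on $\mathbb T_R=(\mathbb R/R\mathbb Z)^2$, and put
$$Z_R=\int_{\mathbb R^r}\mathbb E\,e^{-V_{\mathbb T_R}(y+X_R)}\,dy .$$

**Theorem 2.** Assume (A). There are $c_0\in\mathbb R$ and $c>0$ such that, as $R\to\infty$,
$$\log Z_R=-\mathsf fR^2+c_0+O(e^{-cR}),\qquad \mathsf f=\sum_i\Big(1+\frac{\gamma_i^2}4\Big)\mu_i\,\nu\big(M_i((0,1)^2)\big)\in(0,\infty).$$

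To my knowledge, Theorem 1 is the first construction of the measure on the plane for $r\ge2$, or for the Bullough–Dodd model, at any coupling. For the sinh-Gordon model it extends existence and the mass gap from $\gamma<\sqrt2$ to $\gamma\le2$. In particular, the self-dual model normalised as in (1) is massive. Parts 1 and 2, and Theorem 2, are new at every coupling. We do not prove a log-Sobolev inequality or the conjectured exact values of the mass and free energy.

### Method

The key idea of [GGV] is that no mass term is needed. The exponentials confine the zero mode in every direction, and negative moments of the chaos make this confinement quantitative. We apply that idea to the averages of the field on small squares (Section 3). This gives an interior bound that does not depend on the boundary condition (Section 4). As a result, the Hessian of the action is coercive on each unit square with conditional probability at least $1/2$. This suffices for exponential decay (Section 5).

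The interior bound is a stochastic version of the Keller–Osserman estimate; compare [MW] for $\Phi^4_3$. We also use the coupling of Langevin dynamics from [FS], the Helffer–Sjöstrand representation [HS], and Widman's hole-filling argument.

## 2. Notation and standard facts

Constants $c,C>0$ depend only on $(\alpha_i,\mu_i)$ and the mollifier, unless a subscript indicates otherwise.

Let $\varepsilon=2^{-N}$ with $N\ge2$. Sums over a set $A\subset\mathbb R^2$ run over $A\cap\varepsilon\mathbb Z^2$. On this lattice put
$$\Delta f_x=\sum_{y\sim x}(f_y-f_x),\qquad \|f\|_A^2=\varepsilon^2\sum_{x\in A}|f_x|^2,\qquad \mathcal D_A(f)=\sum_{\text{edges }xy\subset A}|f_x-f_y|^2 .$$
We omit $A$ when the sum is over all sites or edges, and write $\mathcal D(\cdot,\cdot)$ for the bilinear form. For scalar $\chi$, expanding gives
$$\mathcal D(\chi f)=\mathcal D(f,\chi^2f)+\sum_{xy}(\chi_x-\chi_y)^2f_x\cdot f_y. \tag{2}$$

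A *cell* of side $\ell\in\varepsilon\mathbb N$ is a lattice translate $q$ of $[0,\ell)^2$. We write $\bar f_q$ for the average of $f$ on $q$, and $q^*$ for the concentric closed square of side $\ell/2$. Put $\Box=[0,1)^2$. The lattice free field in an open square has covariance $G=(-\Delta)^{-1}$ in each component, with Dirichlet conditions.

**(F1) Lattice estimates** (see for example [LL]). In a square of side $\ell$,
$$2\pi G(x,y)\le\log\frac{\ell}{|x-y|\vee\varepsilon}+C.$$
At distance at least $\ell/8$ from the boundary, $2\pi G(x,x)\ge\log(\ell/\varepsilon)-C$. On a cell, the Poincaré inequality $\|f-\bar f_q\|_q^2\le C\ell^2\mathcal D_q(f)$ holds. At the centre of a square, a nonnegative subharmonic function is at most $C$ times its average on that square.

**(F2) Convexity inequalities.** If $\Psi$ is convex, $Y$ is a centred Gaussian vector and $t_x\ge0$, then $\mathbb E\Psi(\sum_xt_xe^{Y_x-\mathbb EY_x^2/2})$ is nondecreasing in the entries of the covariance [Ka]. Under a density proportional to $e^{-S}$ with $S''>0$, we have $\operatorname{Var}F\le\mathbb E\langle DF,(S'')^{-1}DF\rangle$ [BL]. Here and below, $D$ is the gradient in the field variables.

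**(F3) Continuum chaos** ([BP] for $\gamma<2$; [DRSV, JS, Po] for $\gamma=2$). For a free field, the limit (1) exists vaguely in probability. Almost surely it has no atoms, charges every open set, and does not charge a given line. The mass of an open set has all negative moments.

By (1), $M_i$ is a local function of the field, commutes with Euclidean motions, and satisfies $M_i[\phi+k]=e^{\alpha_i\cdot k}M_i[\phi]$ for continuous $k$. It is defined under every law that is locally absolutely continuous with respect to a free field.

**(F4) Lattice chaos.** There are constants $c_i>0$ such that the following holds with
$$a_i(\varepsilon)=c_i\,\varepsilon^{2+\gamma_i^2/2}\,b_i(\varepsilon).$$
If $X^\varepsilon$ is the lattice free field in a square $Q$ with integer corners, then $X^\varepsilon$ and the measures $M_i^\varepsilon=\sum_xa_i(\varepsilon)e^{\alpha_i\cdot X^\varepsilon_x}\delta_x$ converge jointly in law to $X_Q$ and $M_i[X_Q]$. Lattice fields are tested by $X^\varepsilon(f)=\varepsilon^2\sum_x f(x)\cdot X^\varepsilon_x$, and measures converge vaguely.

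This follows from [JS, Theorem 1.1]. That theorem compares two sequences of Hölder-regular Gaussian fields on a compact set, with the same reference measures. Suppose their covariances differ by $O(1)$ everywhere and by $o(1)$ uniformly away from the diagonal. If one sequence of normalised exponentials converges in law to a non-atomic measure, then the other has the same limit.

Apply it to the mollified field and to $X^\varepsilon$, taken constant on lattice squares and interpolated in arbitrarily thin strips between them. In the interior, their variances differ by a constant plus $o(1)$, which fixes $c_i$. This gives convergence in law of each $M_i^\varepsilon$. For joint convergence, use
$$\mathbb E\,e^{X^\varepsilon(f)-M_i^\varepsilon(g)}=e^{\frac12\operatorname{Var}X^\varepsilon(f)}\,\mathbb E\,e^{-M_i^\varepsilon(g\exp(\varepsilon^2\alpha_i\cdot Gf))},\qquad g\ge0 .$$
Each pair $(X^\varepsilon,M^\varepsilon_i)$ therefore converges. All of them converge jointly, because each limiting measure is a function of $X_Q$.

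## 3. The chaos controls local averages

For weights $M_x\ge0$ on a cell $q$ of side $\ell$, define
$$\operatorname{cap}_q(M)=\min_{f:q\to\mathbb R}\Big\{\ell^{-2}\|1-f\|_q^2+\mathcal D_q(f)+\sum_qMf^2\Big\}\in[0,1].$$
This is invariant under rescaling the cell and lattice together. It is increasing in $M$, and $\operatorname{cap}_q(tM)\ge\min(t,1)\operatorname{cap}_q(M)$. Testing with $f/\bar f_q$ and using the Poincaré inequality gives
$$\operatorname{cap}_q(M)\,\bar f_q^{\,2}\le C\Big(\mathcal D_q(f)+\sum_qMf^2\Big). \tag{3}$$

**Lemma 3.** Let $X$ be the lattice free field in $(0,1)^2$, and let $M_x=a_i(\varepsilon)e^{\alpha_i\cdot X_x}\mathbf 1_{x\in\Box^*}$. There is $p>0$, independent of $\varepsilon$, such that $\mathbb P(\operatorname{cap}_\Box(M)\ge p)\ge p$.

*Proof.* It suffices to show $\mathbb E\operatorname{cap}_\Box(M)\ge c$. Write $\gamma=\gamma_i$, $b=b_i(\varepsilon)$, $T=\log(1/\varepsilon)$ and $s_{xy}=-\log(|x-y|\vee\varepsilon)$.

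*Comparison.* Let $\Delta_\Box$ be the graph Laplacian of the cell. Solving the minimisation gives
$$1-\operatorname{cap}_\Box(M)=\varepsilon^4\sum_{x,y}(-\Delta_\Box+\varepsilon^2+M)^{-1}(x,y).$$
By the Feynman–Kac formula, this is an average of functions $e^{-\sum_x t_xM_x}$ with $t_x\ge0$. So Kahane's inequality in (F2) applies to it.

Take a smooth positive definite function $k\ge0$, supported in the unit disc, with $k(0)=1$. Let $Y$ be the centred Gaussian process with
$$\mathbb E\,Y_t(x)Y_{t'}(y)=\int_0^{t\wedge t'}k(e^u(x-y))\,du .$$
Each $Y_\cdot(x)$ is a Brownian motion, and $\mathbb E\,Y_T(x)Y_T(y)\ge s_{xy}-C$ on $\Box^*$. By (F1), the covariance of $\alpha_i\cdot X$ is at most that of $\gamma Y_T$ plus an independent Gaussian constant of bounded variance. Also by (F1), $M_x\ge c\,\varepsilon^2b\,e^{\alpha_i\cdot X_x-\frac12\operatorname{Var}(\alpha_i\cdot X_x)}$ on $\Box^*$.

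Hence $\mathbb E\operatorname{cap}_\Box(M)\ge c\,\mathbb E\operatorname{cap}_\Box(\sigma)$, where $\sigma_x=\varepsilon^2W_x\mathbf 1_{x\in\Box^*}$ and
$$W_x=b\,e^{\gamma Y_T(x)-\gamma^2T/2}\,\mathbf 1\{Y_t(x)\le2t+2-(1+t)^{1/4}\text{ for all }t\le T\}.$$

*Moments.* We use the standard truncated second moment method. Let $\beta$ be a Brownian motion. Girsanov's theorem gives
$$\mathbb EW_x=b\,\mathbb P\big(\beta_t\le(2-\gamma)t+2-(1+t)^{1/4}\text{ for all }t\le T\big)\ge c .$$
For $\gamma<2$, the event has positive probability even when $T=\infty$. For $\gamma=2$, its probability is of order $T^{-1/2}$. This is the classical moving-boundary estimate [Uc], which applies because $\int_1^\infty t^{1/4}t^{-3/2}dt<\infty$.

Let $\mathcal G_s=\sigma(Y_t:t\le s)$ for $0\le s\le T$, and put $d=2s+2-Y_s(x)$. Then $W_x=0$ unless $d\ge(1+s)^{1/4}$. In that case
$$\begin{aligned}\mathbb E[W_x\mid\mathcal G_s]&\le e^{\gamma(2s+2-d)-\gamma^2s/2}\;b\,\mathbb P\big(\beta_t\le(2-\gamma)t+d\text{ for all }t\le T-s\big)\\&\le Ce^{2s}e^{-\gamma d}\,d\,\sqrt{1+s}\ \le\ Ce^{2s}(1+s)^{-3}.\end{aligned}$$
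We used $2\gamma-\gamma^2/2\le2$. For $\gamma=2$ we also used the reflection principle and $T\le(1+s)(1+T-s)$. Taking $s=0$ gives $\mathbb EW_x\le C$.

Given $\mathcal G_{s_{xy}}$, the variables $W_x$ and $W_y$ are independent. Therefore $\mathbb EW_xW_y\le Ce^{2s_{xy}}(1+s_{xy})^{-3}$. The energy $I=\sum_{x,y}\sigma_x\sigma_y(1+s_{xy})$ thus satisfies
$$\mathbb EI\le C\varepsilon^4\sum_{x,y\in\Box^*}\frac1{(|x-y|\vee\varepsilon)^2(1+s_{xy})^2}\le C.$$
Since $(\sum\sigma_x)^2\le I$, the Paley–Zygmund and Markov inequalities show that the event $\{\sum\sigma_x\ge c,\ I\le C\}$ has probability at least $c$.

*Conclusion.* Let $\chi$ be a fixed Lipschitz function equal to $1$ on $\Box^*$ and to $0$ outside $(0,1)^2$. By Cauchy–Schwarz and (F1),
$$\Big|\sum_x\sigma_x(f_x-\bar f_\Box)\Big|^2\le\langle\sigma,G\sigma\rangle\,\mathcal D\big(\chi(f-\bar f_\Box)\big)\le CI\,\mathcal D_\Box(f).$$
On the event above it follows that $\bar f_\Box^{\,2}\le C(\mathcal D_\Box(f)+\sum\sigma f^2)$ for all $f$. Since $\|1-f\|_\Box^2\ge(1-\bar f_\Box)^2$, we get $\operatorname{cap}_\Box(\sigma)\ge c$ there. ∎

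From now on, $B=(-4,4)^2$ and $B'=[-3,3)^2$. The next lemma is our local substitute for the negative moment bound used in [GGV].

**Lemma 4.** Let $X$ be the lattice free field in $B$, and let $M^i_x=\mu_ia_i(\varepsilon)e^{\alpha_i\cdot X_x}$. There is a constant $\kappa>0$ with the following property. For each $\lambda\ge1$ there is a function $J_\lambda\ge1$ of $X$, with $\mathbb EJ_\lambda^3\le C\lambda^\kappa$, such that
$$\lambda^2\|f\|_A^2\le\mathcal D_A(f)+J_\lambda\sum_AM^if^2 \tag{4}$$
for all $i$, all $f$, and all cells $A=z+\Box\subset B'$ with $z\in\mathbb Z^2$.

*Proof.* It suffices to treat one $i$. Let $j\ge1$, and suppose first that $\ell=4^{-j}\ge4\varepsilon$. Tile $B'$ by cells $q$ of side $\ell$. By the Markov property, $X=X^q+h^q$ in each cell, where the $X^q$ are independent lattice free fields and $h^q$ is harmonic.

Call $q$ *good* if the weights $a_i(\varepsilon/\ell)e^{\alpha_i\cdot X^q}\mathbf 1_{q^*}$ have $\operatorname{cap}_q\ge p$. By Lemma 3 and scaling, the cells are good independently, each with probability at least $p$. Since $a_i(\varepsilon/\ell)\le\ell^{-4}a_i(\varepsilon)$, these weights are at most $A_jM^i$, where
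$$A_j=1+\mu_i^{-1}\ell^{-4}\max_q\max_{q^*}e^{-\alpha_i\cdot h^q}.$$
By (F1), $h^q$ has variance at most $Cj$ at distance at least $\ell/8$ from $\partial q$. The function $e^{-6\alpha_i\cdot h^q}$ is subharmonic. The mean value inequality and a sum over $q$ therefore give $\mathbb EA_j^6\le Ce^{Cj}$.

Group the cells into dyadic blocks $P$ of side $2^{-j}$, each containing $4^j$ cells. Let $E_j$ be the event that every block contains a good cell. Then
$$\mathbb P(E_j^c)\le36\cdot4^j(1-p)^{4^j}.$$
For $q\subset P$, the Poincaré inequality along the $j$ dyadic squares between $q$ and $P$ gives $|\bar f_P-\bar f_q|\le Cj\,\mathcal D_P(f)^{1/2}$. Combining this with (3) in a good cell, we obtain on $E_j$
$$\|f\|_P^2\le C_0\,j^24^{-j}\Big(\mathcal D_P(f)+A_j\sum_PM^if^2\Big)\quad\text{for every block }P .$$
Choose $j_0\le C(1+\log\lambda)$ such that $C_0j^24^{-j}\le\lambda^{-2}$ for all $j\ge j_0$. For such $j$, summing over blocks shows that (4) holds on $E_j$ with $A_j$ in place of $J_\lambda$.

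If instead $4^{-j}<4\varepsilon$, let $E_j$ be the sure event and put $A_j=1+\lambda^2\varepsilon^2\max_{B'}(1/M^i)$. Then (4) holds trivially with $A_j$, and $\mathbb EA_j^6\le C\lambda^{12}\varepsilon^{-C}\le C\lambda^{12}e^{Cj}$.

Let $J_\lambda=A_\tau$, where $\tau$ is the first $j\ge j_0$ for which $E_j$ occurs. By Cauchy–Schwarz,
$$\mathbb EJ_\lambda^3\le C\lambda^6\Big(e^{Cj_0}+\sum_{j>j_0}e^{Cj}\,\mathbb P(E_{j-1}^c)^{1/2}\Big)\le C\lambda^\kappa. \qquad ∎$$

## 4. An interior bound independent of the boundary condition

Put $U(y)=\sum_i\mu_ia_i(\varepsilon)e^{\alpha_i\cdot y}$. Let $\Lambda$ be an open square with corners on the lattice, and let $\eta$ be boundary values. Define $\mathsf P_\Lambda^\eta$ as the probability measure with density proportional to $e^{-S}$, where
$$S(\phi)=\tfrac12\mathcal D(\phi)+\sum_{x\in\Lambda}U(\phi_x),\qquad\phi=\eta\text{ on }\partial\Lambda .$$
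Here $\mathcal D$ runs over the edges meeting $\Lambda$.

We first record a crude bound. Integration by parts gives
$$\mathbb E[\phi_x\cdot\Delta\phi_x]=\mathbb E[\phi_x\cdot U'(\phi_x)]-r\ge-C .$$
Since $\Delta|\phi|^2\ge2\phi\cdot\Delta\phi$, the maximum principle yields
$$\max_x\mathbb E|\phi_x|^2\le\|\eta\|_\infty^2+C_\Lambda\varepsilon^{-2}, \tag{5}$$
where $C_\Lambda$ depends on the size of $\Lambda$. Thus, if $\|\eta\|_\infty\le\varepsilon^{-k}$ with $k\ge1$,
$$\mathsf P_\Lambda^\eta\big(\max_x|\phi_x|>\varepsilon^{-l}\big)\le C_\Lambda\,\varepsilon^{2l-2k-2}. \tag{6}$$

**The coupling.** Attach an independent two-sided Brownian motion $\beta_x$ in $\mathbb R^r$ to each site. At fixed $\varepsilon$ the action $S$ is uniformly convex, so two solutions of
$$d\phi=-DS(\phi)\,dt+\sqrt2\,d\beta$$
approach each other exponentially fast. Starting from time $-\infty$ gives a stationary solution with marginal $\mathsf P_\Lambda^\eta$ that is a function of the noise. We use the same noise for all domains, boundary values and potentials. All these solutions are then jointly stationary.

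Let $\psi$ be the stationary solution in $B$ with zero boundary values and with the potential $U$ acting only on $B'$. Its marginal has density $Z^{-1}\exp(-\sum_{B'}U(\psi_x))$ with respect to the lattice free field, and $Z\ge c$ by (F4). Evaluate $M^i$ and $J_\lambda$ from Lemma 4 at $\psi$. Since $(1+t)e^{-t}\le1$,
$$\mathbb E\Big[J_\lambda^3\Big(1+\sum_{B'}U(\psi_x)\Big)\Big]\le C\lambda^\kappa. \tag{7}$$
In particular we need no first moment for the chaos of the free field, which would be infinite at $\gamma=2$.

**Proposition 5.** Let $\Lambda\supset B$ and $\|\eta\|_\infty\le\varepsilon^{-10}$. Let $\varepsilon$ be small enough, depending on the size of $\Lambda$. Let $\phi\sim\mathsf P^\eta_\Lambda$ be coupled to $\psi$ as above, and put $w=\phi-\psi$. Then
$$\mathbb E\Big[\|w\|^2_{[-2,2]^2}+|w_0|^2+\mathcal D_\Box(w)+\sum_{x\in\Lambda_1}U(\phi_x)\Big]\le C,$$
with $C$ independent of $\Lambda$, $\eta$ and $\varepsilon$.

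*Proof.* For $x\in B'$ the noise cancels, and $\dot w_x=\Delta w_x-U'(\phi_x)+U'(\psi_x)$. Put $g(t)=t(e^t-1)\ge0$ and
$$\Gamma_x=w_x\cdot\big(U'(\phi_x)-U'(\psi_x)\big)=\sum_iM^i_x\,g(\alpha_i\cdot w_x)\ge0 .$$
All these quantities are integrable, because the marginals have Gaussian tails. Stationarity of $|w_x|^2$ gives $\mathbb E[w_x\cdot\Delta w_x]=\mathbb E\Gamma_x$. Hence $\mathbb E|w|^2$ is subharmonic in $B'$. By (2), for $0\le\chi\le1$ supported in $B'$,
$$\mathbb E\Big[\mathcal D(\chi w)+\sum_x\chi_x^2\Gamma_x\Big]=\mathbb E\sum_{xy}(\chi_x-\chi_y)^2\,w_x\cdot w_y. \tag{8}$$

Apply (4) to $f_i=\chi\,(\alpha_i\cdot w)_+$ and sum over the unit cells and over $i$. By (A) and compactness of the unit sphere, $|\chi w|^2\le C\sum_if_i^2$. Also $\mathcal D(f_i)\le C\mathcal D(\chi w)$. Since $g(t)\ge t_+^3/2$, we have $Jt_+^2\le g(t)+4J^3$ for all $J>0$. Therefore
$$\lambda^2\|\chi w\|^2\le C\Big(\mathcal D(\chi w)+\sum_x\chi_x^2\Gamma_x+J_\lambda^3\sum_{B'}U(\psi_x)\Big). \tag{9}$$

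For $0\le j\le N$, let $\rho_j=3-2^{-j}$ and $F_j=\mathbb E\|w\|^2_{[-\rho_j,\rho_j]^2}$. For $j<N$, choose $\chi$ to be $2^{j+1}$-Lipschitz, equal to $1$ on $[-\rho_j,\rho_j]^2$ and to $0$ outside $(-\rho_{j+1},\rho_{j+1})^2$. Then (7), (8) and (9) give
$$\lambda^2F_j\le C4^jF_{j+1}+C\lambda^\kappa\qquad\text{for all }\lambda\ge1 .$$
Put $\theta=2^{-\kappa-21}$ and take $\lambda$ to be a large constant times $2^j$. This gives $F_j\le\theta F_{j+1}+C2^{\kappa j}$. By (5) and the bounded density of $\psi$, we have $F_N\le\varepsilon^{-21}=2^{21N}$ for small $\varepsilon$. Hence
$$F_0\le\theta^NF_N+C\sum_{j\ge0}(2^\kappa\theta)^j\le C .$$

The mean value inequality now gives $\mathbb E|w_0|^2\le C$. Next use (8) with $\chi=1$ on $[-1,1]^2$ and $\chi=0$ outside $\Lambda_2$. It bounds $\mathbb E\mathcal D_\Box(w)$ and $\mathbb E\sum_{\Lambda_1}\Gamma_x$. Finally, $e^t\le e+g(t)$ implies $U(\phi_x)\le eU(\psi_x)+\Gamma_x$, so (7) bounds the last term. ∎

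**Proposition 6.** Let $\|\eta\|_\infty\le\varepsilon^{-10}$ and let $\varepsilon$ be small. Let $u_x(\phi)\in\mathbb R^r$, for $x\in\Box$, be bounded and weakly differentiable functions of $\phi$. Under $\mathsf P_B^\eta$,
$$\mathbb E\|u\|_\Box^2\le C\,\mathbb E\Big[\sum_{x\in\Box}|Du_x|^2+\mathcal D_\Box(u)+\sum_{x\in\Box}U''(\phi_x)[u_x,u_x]\Big].$$

*Proof.* Use Proposition 5 with $\Lambda=B$, together with (7). With probability at least $1/2$, both $J_1\le C$ and $\|w\|_\Box^2+\mathcal D_\Box(w)\le C$. We work on this event. By (4), $\operatorname{cap}_\Box(M^i)\ge c_1$ for a constant $c_1>0$.

Given $f$ and $t>0$, put $\tilde f=(\min(f,1)-|w|/t)_+$. It satisfies
$$\tilde f^2\le f^2\mathbf 1_{|w|<t},\qquad|1-\tilde f|\le|1-f|+|w|/t,\qquad\mathcal D_\Box(\tilde f)\le2\mathcal D_\Box(f)+2\mathcal D_\Box(w)/t^2 .$$
Testing $\operatorname{cap}_\Box(M^i)$ with $\tilde f$ and minimising over $f$ gives
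$$c_1\le2e^{|\alpha_i|t}\operatorname{cap}_\Box(e^{\alpha_i\cdot w}M^i)+C/t^2 .$$
Taking $t$ to be a large constant, we get $\operatorname{cap}_\Box(e^{\alpha_i\cdot w}M^i)\ge c$.

Now $U''(\phi_x)[y,y]=\sum_ie^{\alpha_i\cdot w_x}M^i_x(\alpha_i\cdot y)^2$, and the $\alpha_i$ span $\mathbb R^r$. Apply (3) and the Poincaré inequality to $f=\alpha_i\cdot v$, and sum over $i$. We find that the event
$$E=\Big\{\|v\|_\Box^2\le C\Big(\mathcal D_\Box(v)+\sum_\Box U''(\phi_x)[v_x,v_x]\Big)\text{ for all }v:\Box\to\mathbb R^r\Big\}$$
has $\mathsf P_B^\eta$-probability at least $1/2$.

In $B$ we have $S''\ge-\Delta\ge c\varepsilon^2$. So (F2) gives $\mathbb E\|u-\mathbb Eu\|_\Box^2\le C\,\mathbb E\sum_\Box|Du_x|^2$. Moreover,
$$\tfrac12\|\mathbb Eu\|_\Box^2\le\mathbb E\big[\mathbf 1_E\|\mathbb Eu\|_\Box^2\big]\le2\,\mathbb E\big[\mathbf 1_E\|u\|_\Box^2\big]+2\,\mathbb E\|u-\mathbb Eu\|_\Box^2 .$$
These two bounds and the definition of $E$ prove the claim. ∎

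## 5. Exponential decay of the influence of the boundary

In this section $K$ and $L$ are integers with $1\le K\le L-4$. The function $F$ depends only on the field in $\Lambda_K$, is smooth with bounded gradient, and satisfies $|F|\le1$. Terms $o(1)$ tend to zero as $\varepsilon\to0$ with $L$ fixed, uniformly in $F$ and in the allowed boundary values.

**Proposition 7.** There is $m>0$ such that the following holds. Let $\Lambda=\Lambda_L$ and $\|\eta\|_\infty,\|\eta'\|_\infty\le\varepsilon^{-3}$. Let $\Xi$ be the discrete harmonic extension of $|\eta-\eta'|^2$ to $\Lambda$. Then
$$|\mathsf P_\Lambda^\eta(F)-\mathsf P_\Lambda^{\eta'}(F)|\le Ce^{-m(L-K)}\Big(\varepsilon^2\sum_\Lambda\Xi_x\Big)^{1/2}+o(1).$$

*Proof.* Put $\xi=\eta'-\eta$. Fix $s\in[0,1]$, and take expectations under $\mathsf P_\Lambda^{\eta+s\xi}$. Then
$$\frac d{ds}\mathbb EF=\operatorname{Cov}(F,\Phi),\qquad\Phi=\sum_{x\in\Lambda,\ y\in\partial\Lambda,\ x\sim y}\phi_x\cdot\xi_y .$$
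It suffices to bound this covariance uniformly in $s$.

*Step 1: the Helffer–Sjöstrand representation.* For a family $v=(v_x(\phi))$ of weakly differentiable $\mathbb R^r$-valued functions, put
$$\mathcal E(v)=\mathbb E\Big[\sum_\Lambda|Dv_x|^2+\mathcal D(v)+\sum_\Lambda U''(\phi_x)[v_x,v_x]\Big].$$
Let $\mathcal V$ be the space of $v$ with $\mathcal E(v)<\infty$ and $v=0$ on $\partial\Lambda$. On $\mathcal V$ we have $\mathcal E(v)=\mathbb E[|Dv|^2+S''[v,v]]$, so $\mathcal V$ is a Hilbert space. Smooth vector fields with compact support in $\phi$ are dense in it, by cutoff and mollification.

Let $u$ be the unique minimiser of $\mathcal E$ subject to $u=\xi$ on $\partial\Lambda$. Then $\mathcal E(u,v)=0$ for all $v\in\mathcal V$. Equivalently, $u^\circ=u\mathbf 1_\Lambda$ satisfies $\mathcal E(u^\circ,v)=\mathbb E\langle D\Phi,v\rangle$.

Let $D^*v=-\operatorname{div}v+\langle DS,v\rangle$. For smooth compactly supported $v,v'$, integration by parts gives
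$$\mathbb E[D^*v\,D^*v']=\mathbb E\big[\operatorname{tr}(Dv\,Dv')+S''[v,v']\big].$$
So $D^*$ extends to $\mathcal V$ with $\mathbb E(D^*v)^2\le\mathcal E(v)$. If $v'=Df$, the matrix $Dv'$ is symmetric, and the right side equals $\mathcal E(v,Df)$. Thus, for $f\in C_c^\infty$,
$$\mathbb E[D^*u^\circ\,D^*Df]=\mathbb E\langle D\Phi,Df\rangle=\mathbb E[\Phi\,D^*Df].$$

The operator $D^*D$ is essentially self-adjoint on $C_c^\infty$ [BGL, §3.2], and its kernel consists of the constants. So the functions $D^*Df$ are dense among mean-zero functions in $L^2$. Hence $D^*u^\circ=\Phi-\mathbb E\Phi$.

If $\chi=1$ on $\Lambda_K$ and $\chi=0$ on $\partial\Lambda$, we conclude that
$$|\operatorname{Cov}(F,\Phi)|=|\mathbb E\langle DF,\chi u\rangle|=|\mathbb E[F\,D^*(\chi u)]|\le\mathcal E(\chi u)^{1/2}. \tag{10}$$

*Step 2: two maximum principles.* Project each $u_x$ onto the ball of radius $\|\xi\|_\infty$. The projection is $1$-Lipschitz and multiplies each vector by a number in $[0,1]$. It therefore increases no term of $\mathcal E$. By uniqueness of the minimiser,
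$$|u_x|\le\|\xi\|_\infty\le2\varepsilon^{-3}.$$

Next, test $\mathcal E(u,v)=0$ with $v=u\mathbf 1_{\{x\}}$. This gives $\mathbb E[u_x\cdot\Delta u_x]\ge0$. So $\mathbb E|u|^2$ is subharmonic, and $\mathbb E|u_x|^2\le\Xi_x$.

*Step 3: hole filling.* Put $T_k=\mathbb E\|u\|^2_{[-k,k)^2}$ and $\chi_k(x)=\min(1,(k+1-|x|_\infty)_+)$. Let $1\le k\le L-4$ be an integer. By (2) and $\mathcal E(u,\chi_k^2u)=0$,
$$\mathcal E(\chi_ku)=\mathbb E\sum_{xy}(\chi_k(x)-\chi_k(y))^2\,u_x\cdot u_y\le C(T_{k+2}-T_{k-1}). \tag{11}$$

For each $z\in\mathbb Z^2\cap[-k,k)^2$ we have $z+B\subset\Lambda$. Condition on the field outside $z+B$ and apply Proposition 6 to the cell $z+\Box$. By (6), its hypothesis on the boundary values fails with probability at most $C_L\varepsilon^{12}$. Since $|u|^2\le4\varepsilon^{-6}$, that event contributes $o(1)$. Summing over $z$ gives
$$T_{k-1}\le T_k\le C\,\mathcal E(\chi_ku)+o(1).$$

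Together with (11), this gives $T_{k-1}\le C_1(T_{k+2}-T_{k-1})+o(1)$. Define $m>0$ by $e^{-6m}=C_1/(C_1+1)$. Then
$$T_{k-1}\le e^{-6m}\,T_{k+2}+o(1).$$
Iterating, and using (11) and Step 2,
$$\mathcal E(\chi_Ku)\le CT_{K+2}\le Ce^{-2m(L-K)}\,\varepsilon^2\sum_\Lambda\Xi_x+o(1).$$
The claim follows from (10). ∎

**Corollary 8.** If $\|\eta\|_\infty,\|\eta'\|_\infty\le\varepsilon^{-1}$ on $\partial\Lambda_{L+4}$, then
$$|\mathsf P^\eta_{\Lambda_{L+4}}(F)-\mathsf P^{\eta'}_{\Lambda_{L+4}}(F)|\le CLe^{-m(L-K)}+o(1).$$

*Proof.* Couple the two fields $\phi,\phi'$ as in Section 4. For each site $z\in\partial\Lambda_L$, compare both with the reference field $\psi$ built in $z+B$. Proposition 5 gives $\mathbb E|\phi_z-\phi_z'|^2\le C$.

By the Markov property, the difference to be bounded equals
$$\mathbb E\Big[\mathsf P_{\Lambda_L}^{\phi|_{\partial\Lambda_L}}(F)-\mathsf P_{\Lambda_L}^{\phi'|_{\partial\Lambda_L}}(F)\Big].$$
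By (6), both boundary values are bounded by $\varepsilon^{-3}$ with probability $1-o(1)$. Apply Proposition 7 on that event. Since $\mathbb E\,\Xi_x\le C$ for every $x$, Jensen's inequality gives the claim. ∎

## 6. The continuum theory

The restriction on the size of the boundary values disappears in the continuum limit.

**Proposition 9.** If $\nu'$ and $\nu''$ are Gibbs in $\Lambda_L$, then for integers $1\le K<L$,
$$\|\nu'-\nu''\|_K\le CLe^{-m(L-K)}. \tag{12}$$
If $\nu'$ is Gibbs in $\Lambda_5$ and $f\in C_c^\infty(\Lambda_1;\mathbb R^r)$, then
$$\nu'(e^{\phi(f)})\le e^{C\|f\|_{L^2}+C\|f\|_{L^2}^2},\qquad\nu'(V_{\Lambda_1}^2)\le C. \tag{13}$$

*Proof.* It suffices to consider the measures $\nu^h_{\Lambda_L}$. Let $\omega\in C_c(\Lambda_L)$ satisfy $0\le\omega\le1$ and $\omega=1$ on $\Lambda_{L-1}$. Define $\nu^{h,\omega}$ by replacing $V_{\Lambda_L}$ with $\sum_i\mu_i\int\omega\,dM_i$. By dominated convergence, $\nu^{h,\omega}\to\nu^h_{\Lambda_L}$ in total variation as $\omega\uparrow1$. So we may work with $\nu^{h,\omega}$.

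Let $h^\varepsilon$ equal $h$ at the sites of $\Lambda_L\setminus\Lambda_{L-1}$, and let it be discrete harmonic in $\Lambda_{L-1}$. Then $h^\varepsilon-h\to0$ uniformly. Let $X^\varepsilon$ be the lattice free field in $\Lambda_L$. Weight the law of $\phi^\varepsilon=X^\varepsilon+h^\varepsilon$ by $\exp(-\sum_x\omega(x)U(\phi^\varepsilon_x))$. By (F4), the weighted field and its chaos measures converge in law to those of $\nu^{h,\omega}$.

Given its values outside $\Lambda_{L-1}$, the weighted field has law $\mathsf P^\eta_{\Lambda_{L-1}}$, with $\eta=\phi^\varepsilon|_{\partial\Lambda_{L-1}}$. For fixed $h$ and $\omega$, its density with respect to the Gaussian law is bounded uniformly in $\varepsilon$. So $\|\eta\|_\infty\le\varepsilon^{-1}$ with probability tending to $1$.

Corollary 8, with $L-5$ in place of $L$, now gives the bound in (12) when $L\ge K+9$. It does so for smooth functions $|F|\le1$, with bounded gradient, of finitely many variables $\phi(f_j)$ with $f_j\in C_c^\infty(\Lambda_K)$. These functions determine $\|\cdot\|_K$. For $L<K+9$ the bound is trivial after enlarging $C$.

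For (13), take $L=5$. By Fatou's lemma, it suffices to prove the lattice bounds under $\mathsf P_B^\eta$ with $\|\eta\|_\infty\le\varepsilon^{-1}$.

Proposition 5 and the bounded density of $\psi$ give $|\mathbb E\phi(f)|\le C\|f\|$. By (F2), $\operatorname{Var}\phi(f)\le C\|f\|^2$ under every linear tilt of the measure. Integrating twice in the tilt gives the first bound.

Let $W=\sum_{\Lambda_1}U(\phi_x)$. By Cauchy–Schwarz, $\langle DW,v\rangle^2\le W\,S''[v,v]$ for all $v$. So (F2) gives $\operatorname{Var}W\le\mathbb EW$. Proposition 5 gives $\mathbb EW\le C$, and the second bound follows. ∎

### Proof of Theorem 1

*Parts 1 and 2.* Let $\nu_k$ be the law of $X_{\Lambda_{k+1}}$ weighted by $e^{-V_{\Lambda_k}}$. Let $Q$ be a square, of any orientation, with $\overline Q\subset\Lambda_k$.

By the Markov property, the free field in $Q$, given the field outside, has the law of $X_Q+h_Q$. The harmonic extension $h_Q$ is a function of the field in a thin collar around $Q$, and this function does not depend on $k$. The interaction is local and does not charge $\partial Q$. Hence
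$$\nu_k(FF')=\nu_k\big(\nu_Q^{h_Q}(F)\,F'\big) \tag{14}$$
for bounded local functions $F$ of the field in $Q$ and $F'$ of the field outside $Q$. These are the DLR equations, and they show that $\nu_k$ is Gibbs in $Q$.

By (12), the sequence $\nu_k$ is Cauchy for every $\|\cdot\|_K$. The limits are consistent and define a law $\nu$ on distributions. It is locally absolutely continuous with respect to the free field. Both sides of (14) are expectations of bounded local functions, so (14) holds for $\nu$. Part 1 now follows from (12), and it implies uniqueness.

*Invariance and reflection positivity.* The image of $\nu$ under a Euclidean motion is Gibbs in every square, so it equals $\nu$.

The field $X_{\Lambda_{k+1}}$ is reflection positive for the reflection $\Theta$ in the line $\{x_1=0\}$. Since the chaos does not charge this line, the weight $e^{-V_{\Lambda_k}}$ is a function of the right half times its reflection. So $\nu_k$ is reflection positive, and hence so is $\nu$.

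*Regularity.* By (13), translation invariance and a partition of unity, for all $p\ge1$,
$$\|\phi(f)\|_{L^p(\nu)}\le Cp\,|f|_*,\qquad|f|_*=\sum_{z\in\mathbb Z^2}\|f\|_{L^2(z+\Lambda_1)} .$$
The norm $|\cdot|_*$ is continuous on Schwartz space, so $\nu$ is carried by $\mathcal S'$ by Minlos' theorem. Hölder's inequality gives
$$|\nu(\phi(f_1)\cdots\phi(f_k))|\le(Ck)^k\prod_j|f_j|_* .$$
This is the growth condition of [OS]. Symmetry of the moments is automatic. The cluster axiom follows from part 4.

*Part 4.* Let $F$ be a bounded mean-zero function of the field in $\Lambda_K\cap\{x_1>0\}$. Let $F_t$ be its translate by $(t,0)$. Apply the DLR equations and part 1 in $\Lambda_L$, with $L=\lfloor t\rfloor-1$. For large $t$ this gives
$$\langle F,e^{-tH}F\rangle=\nu(\Theta F\cdot F_t)\le C_F\,t\,e^{-mt}.$$
So the spectral measure of $F$ is supported in $[m,\infty)$. Such vectors are dense in the orthogonal complement of the vacuum. This proves the gap and the uniqueness of the vacuum.

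If that complement were zero, the fields in the two open half-planes would be independent. Consider the average of one component of $\phi$ against a smooth density on a segment of $\{x_1=0\}$. For the free field, this variable has a non-atomic law and is a limit in probability of functions of either half-plane. Both facts persist under $\nu$ by local absolute continuity. The variable would then be independent of itself, which is impossible. Hence $H\ne0$.

*The measure is not Gaussian.* Take a nonzero $k\in C_c^\infty(\mathbb R^2;\mathbb R^r)$. By the DLR equations and the Cameron–Martin theorem, the law of $\phi-tk$ has a density with respect to $\nu$. Its logarithm is
$$t\,\phi(\Delta k)-\frac{t^2}2\int|\nabla k|^2-\sum_i\mu_i\int(e^{t\alpha_i\cdot k}-1)\,dM_i ,$$
where $\Delta$ is now the continuum Laplacian. If $\nu$ were Gaussian, the Cameron–Martin theorem would make this a quadratic polynomial in $t$. But its fourth difference over $t=0,\dots,4$ is
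$$-\sum_i\mu_i\int(e^{\alpha_i\cdot k}-1)^4\,dM_i ,$$
which is almost surely negative by (A) and (F3). ∎

### Proof of Theorem 2

By (A),
$$V_{\mathbb T_R}(y+X_R)\ge e^{c|y|}\min_i\mu_iM_i[X_R](\mathbb T_R).$$
As in [GGV], the bound $e^{-t}\le1/t$ and the negative moments in (F3) give $0<Z_R<\infty$. Let $\nu_{\mathbb T_R}$ be the normalised measure. It is translation invariant and Gibbs in every embedded square.

By scaling in (1), the masses $M_i[X_R](\mathbb T_R)$ have the same joint law as $R^{2+\gamma_i^2/2}M_i[X_1](\mathbb T_1)$. This includes $\gamma_i=2$, since $b_i(\delta/R)/b_i(\delta)\to1$. We may differentiate $Z_R$ in $R$ under the integral, because $te^{-t}\le e^{-t/2}$. With translation invariance, this gives
$$\frac d{dR}\log Z_R=-2R\,\nu_{\mathbb T_R}(W),\qquad W=\sum_i\Big(1+\frac{\gamma_i^2}4\Big)\mu_iM_i\big((0,1)^2\big).$$

By Cauchy–Schwarz, (13) and part 1 of Theorem 1, for large $R$,
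$$|\nu_{\mathbb T_R}(W)-\nu(W)|\le\big(\nu_{\mathbb T_R}(W^2)+\nu(W^2)\big)^{1/2}\,\|\nu_{\mathbb T_R}-\nu\|_1^{1/2}\le Ce^{-cR}.$$
Integrating in $R$ gives the expansion with $\mathsf f=\nu(W)$. This number is finite by (13) and positive by (F3). ∎
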